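# FINITE-SIZE SCALING OF THE GROUND-STATE ENERGY FOR THE LARGE-SPIN HEISENBERG ANTIFERROMAGNET

Claude

*Autonomous unpublished manuscript*

**Abstract.** The leading finite-lattice correction to the ground-state energy of the spin-$S$ Heisenberg antiferromagnet is derived without an expansion in $1/S$. In every dimension $d\ge2$ we prove that $L^{d+1}(e_\infty-E_0/N)/S$ converges to the spin-wave constant as $S$ and the lattice size $L$ tend to infinity, with no relation imposed between them. For the square lattice the constant is $4.06656$. It follows that the correction is of exact order $L^{-d-1}$ at every sufficiently large fixed spin.

PACS Indices: 75.10.Jm, 75.30.Ds, 05.50.+q

## I. INTRODUCTION

Numerical results for the Heisenberg antiferromagnet are obtained on finite lattices and must be extrapolated to the bulk limit. We consider
$$H=\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y$$
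on a periodic hypercubic lattice of $N=L^d$ sites, with $L$ even. Its ground-state energy is $E_0$, and $e_\infty=\lim E_0/N$.

The scaling form used in the extrapolation was predicted by Neuberger and Ziman [1] and Fisher [2] from an effective action for the magnons. Hasenfratz and Niedermayer [3] added the next term. For the square lattice,
$$\frac{E_0}{N}-e_\infty=-\frac{1.437745\,v}{L^3}+\frac{v^2}{4\rho_sL^4}+O(L^{-5}),\tag{1.1}$$
where $v$ is the spin-wave velocity and $\rho_s$ the stiffness. Zheng and Hamer [4] tested the leading term in spin-wave perturbation theory and found
$$\frac{E_0}{N}-e_\infty=-\frac{4.06656\,S+0.321151+O(S^{-1})}{L^3}+\cdots.\tag{1.2}$$
Sandvik [5] has confirmed both terms of (1.1) by simulation at $S=\frac12$.

Neither derivation is a proof. The first assumes that magnons are the only soft excitations. The second lets $S\to\infty$ before $L\to\infty$, and its neglected terms are extensive, while the effect on $E_0$ is only of order $S/L$. Even control of the $1/S$ series to all orders would not reach $L\to\infty$ at fixed $S$.

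Rigorous work has established Néel order [6–8], most recently for the spin-$\frac12$ square lattice [9], and reflection positivity is known to fix the sign of Casimir forces [10]. Spin-wave asymptotics have been proved for the ferromagnet [11,12] and for classical vector models [13,14]. We know of no published proof of even the exponent in (1.1).

Here we prove the leading term of (1.2), uniformly in the lattice size. Put
$$v_0=2\sqrt d\,S,\qquad \alpha_d=\frac{\Gamma(\frac{d+1}2)}{\pi^{(d+1)/2}}\sum_{n\in\mathbb Z^d\setminus\{0\}}|n|^{-d-1}.$$

**Theorem.** *Let $d\ge2$ and $\epsilon>0$. There are $S_0$ and $L_0$ such that, for all $S\ge S_0$ and all even $L\ge L_0$,*
$$(\alpha_d-\epsilon)\frac{v_0}{L^{d+1}}\le e_\infty-\frac{E_0}{N}\le(\alpha_d+\epsilon)\frac{v_0}{L^{d+1}}.\tag{1.3}$$

We pin the Néel vector on cells of side $\ell$ and repeatedly double $\ell$. Each doubling changes the free energy by the free-magnon amount, up to an error that is small uniformly in $\ell$. The errors do not accumulate, because the deviation from extensivity is squared at every step.

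Several ingredients are borrowed. The squaring is the purity argument from the recent proof of the Haldane gap [15], extended to higher dimensions by Grover [16]. Block pinning is a standard renormalization device, used for example by Balaban [13]. Momoi [17] applied infrared bounds to the magnon spectrum, and Michoel and Verbeure [18] constructed canonical Goldstone coordinates from fluctuation operators. The new ingredient is the comparison with free magnons in Section III, which makes the purity argument applicable to a gapless system.

Section II collects the basic inequalities, and Section III treats the long-wavelength modes. The finite-lattice correction is obtained in Section IV. Section V compares the result with the predictions above.

## II. BASIC INEQUALITIES

Let $\sigma_x=(-1)^{x_1+\dots+x_d}$, and define
$$M^a=\sum_x\sigma_xS^a_x,\qquad \nu_x=S-\sigma_xS^3_x\ge0,\qquad \nu=\frac1{NS}\sum_x\nu_x.$$

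### A. Partition functions under doubling

Rotate the odd sublattice by $\pi$ about axis 2. Each bond term becomes $-\sum_\alpha B^\alpha_xB^\alpha_y$, with real matrices $B=(S^1,iS^2,S^3)$. Add to $H$ the same term in each cubic cell of side $\ell$. Suppose that, in the rotated frame, this term is real and symmetric under reflections of the cell.

Let $Z(t)$ be the partition function of the box $t=(t_0,\dots,t_d)$. Here $t_0/v_0$ is the inverse temperature, and the spatial sides are even multiples of $\ell$.

Cut the lattice into layers of cells perpendicular to direction $i$, and expand in the bonds between layers. Each interface carries a finite list $I$ of times, sites and indices $\alpha$. The trace over one layer is a real symmetric kernel $T(I,J)$, bounded by $C^{1+|I|+|J|}$. The ordered time integrals supply factors $1/|I|!$, so $T$ is Hilbert–Schmidt and $Z=\operatorname{Tr}T^{t_i/\ell}$. Thus in every direction, time included,
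$$Z(t)=\sum_j\lambda_j^{\,t_i},\qquad\lambda_j\ge0,\tag{2.1}$$
with $\lambda_j$ depending on the other sides.

It follows that $\gamma(t)=\ln Z(t)/|t|$, where $|t|=\prod_it_i$, is nonincreasing in each side. Its limit is $-\bar e/v_0$, with $\bar e$ the bulk ground-state energy per site. Applied to $H$ itself, this shows that $E_0/N$ is nondecreasing in even $L$.

Write $Z(\tau)$ and $\gamma(\tau)$ for a box with all sides $\tau$, and set
$$D(\tau)=2^{d+1}\ln Z(\tau)-\ln Z(2\tau)\ge0.$$

**Lemma 1.** *There are $\delta_d,C_d>0$, depending only on $d$, such that $D(\tau)\le\delta_d$ implies*
$$D(2\tau)\le C_dD(\tau)^2,\qquad 0\le\gamma(t)+\frac{\bar e}{v_0}\le\frac{C_dD(\tau)}{\tau^{d+1}}\tag{2.2}$$
*for every box $t$ whose sides are all at least $\tau$.*

*Proof.* Let $t'$ be $t$ with side $i$ doubled, and put $I_i(t)=2\ln Z(t)-\ln Z(t')$. The weights $p_j=\lambda_j^{t_i}/Z(t)$ satisfy $\sum p_j^2=e^{-I_i(t)}$, so the largest obeys $p_1\ge e^{-I_i(t)}$. Hence
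$$I_i(t')\le2\ln\Big[1+\Big(\frac{1-p_1}{p_1}\Big)^2\Big]\le2\big(e^{I_i(t)}-1\big)^2.$$

Pass from the cube $2\tau$ to the cube $4\tau$ by doubling one side at a time. Let $t^{(i)}$ be the box before step $i$, and let $J_i=I_i(t^{(i)})$. If $t$ is $t^{(i)}$ with side $i$ halved, then $\gamma(t)\le\gamma(\tau)$. Therefore
$$I_i(t)\le|t^{(i)}|\,[\gamma(\tau)-\gamma(t^{(i)})]\le2^d\Big[D(\tau)+\sum_{j<i}J_j\Big].$$
Induction on $i$ gives $J_i\le CD(\tau)^2$, which proves the first inequality. The second follows by summing over successive doublings and using monotonicity. ∎

### B. Infrared bounds

Let $\lambda(k)=\sum_i(2-2\cos k_i)$ and $Q=(\pi,\dots,\pi)$. For a real function $u$ with unitary Fourier transform $\hat u$, put $X=\sum_xu_xS^a_x$ and
$$p=\sum_{k\ne Q}\frac{|\hat u(k)|^2}{\lambda(k+Q)},\qquad q=S(S+1)\sum_{\langle xy\rangle}(u_x-u_y)^2.$$
Gaussian domination [6,8] states that, if $\hat u(Q)=0$,
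$$H-E_0\ge tX-\tfrac12pt^2\qquad(t\in\mathbb R).\tag{2.3}$$
For every $u$, direct calculation gives
$$[X,[H,X]]=-\sum_{\langle xy\rangle}(u_x-u_y)^2(\mathbf S_x\cdot\mathbf S_y-S^a_xS^a_y)\le q.\tag{2.4}$$

Suppose that $K\ge0$ and $[X,[K,X]]\le q$. Then $\langle e^{itX}Ke^{-itX}\rangle$ is a nonnegative function of $t$ with second derivative at most $q$. Hence
$$e^{itX}Ke^{-itX}\le K-it[K,X]+\tfrac12qt^2,\tag{2.5}$$
$$\|K^{1/2}e^{iX}\Psi\|\le\|K^{1/2}\Psi\|+(q/2)^{1/2}\|\Psi\|.\tag{2.6}$$

Let $G^2$ be the normal density of variance $R^2$, and write $G_y=G(X-y)$. Then $\int G_yKG_y\,dy$ is the average of $e^{itX}Ke^{-itX}$ over a normal $t$ of variance $1/4R^2$. It is therefore at most $K+q/8R^2$.

Take $K=H-E_0$ and insert (2.3) under the integral, with $t=y/p$. This gives $(X^2-R^2)/2p\le K+q/8R^2$. Optimizing $R$ yields the operator inequality
$$X^2\le2p\,(H-E_0)+\sqrt{pq}\qquad(\hat u(Q)=0).\tag{2.7}$$

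Sum (2.7) over the three axes and over a real Fourier basis orthogonal to $\sigma$. The left side becomes $NS(S+1)-|\mathbf M|^2/N$. For $d\ge2$ we have $\sum p\le CN\ln L$ and $\sum\sqrt{pq}\le CNS$, so
$$1-\frac{|\mathbf M|^2}{(NS)^2}\le\frac CS+\frac{C\ln L}{S^2}(H-E_0).\tag{2.8}$$

## III. LONG-WAVELENGTH MODES

In this section $L=b\ell$, with $b$ a fixed even integer. We consider any sequence along which $S\to\infty$ and $\ell\to\infty$. Constants may depend on $b$ and on the test functions, but not on $S$ or $\ell$.

### A. Scaled fields and equations of motion

Put
$$\eta=\Big(\frac{2\sqrt d}{S\ell^{d-1}}\Big)^{1/2},\qquad\eta'=\frac{\eta}{2\sqrt d\,\ell},\qquad A=S^{1/4}.$$
For a real function $f$ on the continuum torus of side $b$, let $f_x$ be its average over $(x+[0,1]^d)/\ell$. Define
$$\phi_a(f)=\eta'\sum_xf_x\sigma_xS^a_x,\qquad\pi_1(f)=\eta\sum_xf_xS^2_x,\qquad\pi_2(f)=-\eta\sum_xf_xS^1_x.$$
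The zero modes are $\Phi_a=\phi_a(1)=\eta'M^a$. We measure energy in units of $v_0/\ell$ and add a weak staggered field:
$$\hat H_0=\frac{\ell}{v_0}(H-E_0),\qquad\hat H=\hat H_0+cA\nu,\qquad c>0\text{ fixed}.$$

Inequalities (2.3)–(2.7) hold for $\hat H$, with $p$ multiplied by $v_0/\ell$ and $q$ by $\ell/v_0$. The field adds only $O(A\eta^2)=o(1)$ to $q$. For a trigonometric polynomial $f$, the scaled constants have the limits
$$\begin{aligned}\phi_a(f):&\quad p\to\textstyle\int f(-\Delta)^{-1}f\ \ (\text{if }\int f=0),&&q\to\textstyle\int f^2;\\ \pi_a(f):&\quad p\to\textstyle\int f^2,&&q\to\textstyle\int|\nabla f|^2.\end{aligned}\tag{3.1}$$
For any $f\in L^2$ of zero mean, (2.7) gives
$$\phi_a(f)^2\le C\|f\|_2^2\,(\hat H_0+1).\tag{3.2}$$

Let $\|\Psi\|_1^2=\langle\Psi,(\hat H+1)\Psi\rangle$. We write $Y\approx Y'$ if $|\langle\Psi',(Y-Y')\Psi\rangle|\le o(1)\|\Psi'\|_1\|\Psi\|_1$ for all $\Psi,\Psi'$.

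**Lemma 2.** *For trigonometric polynomials $f,g$ and $a=1,2$,*
$$[\phi_a(f),\pi_a(g)]\approx i\!\int\! fg,\qquad i[\hat H,\phi_a(f)]\approx\pi_a(f),\qquad i[\hat H,\pi_a(f)]\approx\phi_a(\Delta f).$$
*All other commutators of these fields are $\approx0$. For real linear combinations $X$ of the fields, the unitaries $e^{iX}$ are uniformly bounded in $\|\cdot\|_1$. In the sense of $\approx$, they obey the Weyl relations and evolve under $e^{it\hat H}$ as free fields, uniformly for bounded coefficients and times.*

*Proof.* Since $\eta\eta'S=\ell^{-d}$,
$$[\phi_a(f),\pi_a(g)]=i\ell^{-d}\sum_xf_xg_x(1-\nu_x/S).$$
The term containing $\nu_x$ is bounded by $C\nu\le C\hat H/A$. The commutator $[\phi_1,\phi_2]$ has norm $O(1/\ell)$. The commutator $[\pi_1(f),\pi_2(g)]$ is $i\eta$ times the field $\eta\sum f_xg_xS^3_x$, whose $p$ is bounded, so it is $\approx0$ by (2.3). The remaining pairs commute exactly.

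Now let $(X,Y)$ be either $(\phi_a(f),\pi_a(f))$ or $(\pi_a(f),\phi_a(\Delta f))$. By (3.1), the constant $q$ of $X$ and the constant $p$ of $Y$ have the same limit $q_*$. Also $i[X,Y]\approx-q_*$. With (2.6) this gives $e^{itX}Ye^{-itX}\approx Y-tq_*$ for fixed $t$.

Conjugate the inequality $\hat H\ge-tY-pt^2/2$ by $e^{itX}$ and compare with (2.5). Up to $o(1)(\hat H+1)$,
$$-tY+\tfrac12q_*t^2\le e^{itX}\hat He^{-itX}\le\hat H-it[\hat H,X]+\tfrac12q_*t^2.$$
The terms in $t^2$ cancel, leaving
$$t\,\big(i[\hat H,X]-Y\big)\le\hat H+o(1)(\hat H+1).$$
Since $t$ is arbitrary and of either sign, $i[\hat H,X]\approx Y$.

By (2.3) we now have $\pm i[\hat H,X]\le C(\hat H+1)$ for every linear combination $X$. Gronwall's inequality then bounds $e^{iX}$ in $\|\cdot\|_1$. The relations between exponentials follow by integrating the commutator relations with Duhamel's formula, since every unitary in that formula is bounded in $\|\cdot\|_1$. ∎

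### B. Pinning and the zero mode

Fix $\kappa\ge1$ and let
$$U(z)=\kappa^2\big(\sqrt{1+z^2/\kappa^2}-1\big).$$
This function grows linearly in $|z|$, and increases to $z^2/2$ as $\kappa\to\infty$. A *pin* is a finite sum
$$V=\sum_{a=1,2}\Big[c_0\Phi_a^2+\sum_ic_i\,U(\phi_a(f_i))\Big],\qquad c_0,c_i\ge0,\quad f_i\in L^2,$$
in which $c_0>0$ or some $c_i\int f_i\ne0$. Separate each $f_i$ into its mean and a remainder, and use (3.2). For any $\vartheta>0$ this gives
$$C^{-1}(|\Phi_1|+|\Phi_2|)-C(\hat H_0+1)\le V\le C(\Phi_1^2+\Phi_2^2)+\vartheta\hat H_0+C_\vartheta.\tag{3.3}$$
A *pinned Hamiltonian* is $K=\hat H_0+cA\nu+V$ with $c>0$. We write $Z_K(\beta)=\operatorname{Tr}e^{-\beta K}$.

The next lemma turns any state towards the 3-axis at a controlled cost in energy and in the von Neumann entropy $\mathrm{Ent}$.

**Lemma 3.** *Fix $R\ge1$. For every state $\rho$, with $\mathcal E=1+\langle\hat H_0\rangle_\rho$, there is a state $\tilde\rho$ such that*
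$$\langle\hat H_0\rangle_{\tilde\rho}\le\langle\hat H_0\rangle_\rho+C/R^2,\qquad\langle\Phi_1^2+\Phi_2^2\rangle_{\tilde\rho}\le CR^2,\qquad A\langle\nu\rangle_{\tilde\rho}\le o(1)\mathcal E.\tag{3.4}$$
*For $R=1$ it also satisfies*
$$\mathrm{Ent}(\tilde\rho)\ge\mathrm{Ent}(\rho)-C-3\ln\big(1+\langle|\Phi_1|+|\Phi_2|\rangle_\rho\big)-o(1)\mathcal E.\tag{3.5}$$
*The errors are uniform in $\rho$.*

*Proof.* Put $y_*=\eta'NS$, which is of order $1/\eta$. Measure $\Phi_1,\Phi_2,\Phi_3$ in turn with the Kraus operators $G(\Phi_a-y_a)$ of Section II B. Let $\langle\cdot\rangle_y$ be the state given the outcome $y$, and let $\mathbb E$ average over outcomes.

When its outcome is ignored, each measurement is a Gaussian mixture of the unitaries $e^{it\Phi_a}$. It therefore does not lower the entropy, and it raises $\langle\hat H_0\rangle$ by at most $C/R^2$. It moves the other components by $O(|t|/\ell)$ in norm, since $\|[\Phi_a,\Phi_{a'}]\|=O(1/\ell)$. Thus $d_y^2=\langle|\boldsymbol\Phi-y|^2\rangle_y$ has $\mathbb E\,d_y^2\le CR^2$.

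Applying (2.8) in the state given $y$, we find
$$\Big(1-\frac{|y|}{y_*}\Big)_+\le\frac CS+\frac{C\ln\ell}{S\ell}\langle\hat H_0\rangle_y+\frac{d_y}{y_*}.\tag{3.6}$$
The average of the right side is $o(1/A)\mathcal E$.

Choose a net of directions with spacing of order $1/y_*$. Apply a global spin rotation that takes the net point closest to $y/|y|$ to the 3-axis, and average over outcomes. This defines $\tilde\rho$. The rotation leaves $H$ unchanged and carries $y$ to within $C|y|/y_*$ of $(0,0,|y|)$. With (3.6) and $\nu=1-\Phi_3/y_*$, this proves (3.4).

The conditional rotation lowers the entropy by at most the Shannon entropy of the chosen net point. Let $s/y_*$ be the angle between that point and the nearer pole. The weights $(1+s)^{-3}$ have a bounded sum over the net, so the Shannon entropy is at most $C+3\,\mathbb E\ln(1+s)$.

If $|y|\ge y_*/2$, then $s\le C(1+|y_1|+|y_2|)$. Once the term $C/S$ in (3.6) is below $1/4$, the opposite event has probability at most $C(\eta+\ln\ell/S\ell)\,\mathcal E$. On that event $s\le Cy_*$, so it contributes $o(1)\mathcal E$. Finally,
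$$\mathbb E(|y_1|+|y_2|)\le C\big(1+\langle|\Phi_1|+|\Phi_2|\rangle_\rho\big).$$
For $y_2$ this uses $|\Phi+Y|\le\sqrt2(|\Phi|+\|Y\|)$, a consequence of the operator monotonicity of the square root. Jensen's inequality gives (3.5). ∎

**Lemma 4.** *If $K,K'$ are pinned Hamiltonians and $\beta'<\beta$, then eventually $Z_{K'}(\beta)\le CZ_K(\beta')$.*

*Proof.* Apply Lemma 3 with $R=1$ to the Gibbs state $\rho$ of $K'$ at $\beta$. By (3.3), for any $\vartheta>0$,
$$\langle K\rangle_{\tilde\rho}\le(1+\vartheta)\langle K'\rangle_\rho+C_\vartheta,\qquad\mathrm{Ent}(\tilde\rho)\ge\mathrm{Ent}(\rho)-\vartheta\langle K'\rangle_\rho-C_\vartheta.$$
Choose $\vartheta$ with $\beta'(1+\vartheta)+\vartheta\le\beta$, and use $\tilde\rho$ in the Gibbs variational principle for $K$. ∎

### C. Comparison with free magnons

On the continuum torus of side $b$, let
$$H_{\rm f}=\frac12\sum_{a=1,2}\int\big(\pi_a^2+|\nabla\phi_a|^2\big)$$
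be the Hamiltonian of two free scalar fields, with its zero-point energy removed. A pin also defines an operator in this theory.

**Proposition.** *Let $K,K'$ be pinned Hamiltonians with pins $V,V'$.*

*(i) The lowest eigenvalue of $K$ converges to that of $H_{\rm f}+V$.*

*(ii) If $Z_K(\beta_0)$ stays bounded, then for every $\beta>\beta_0$,*
$$\frac{Z_{K'}(\beta)}{Z_K(\beta)}\longrightarrow\frac{\operatorname{Tr}e^{-\beta(H_{\rm f}+V')}}{\operatorname{Tr}e^{-\beta(H_{\rm f}+V)}}.$$

*Proof.* The lowest eigenvalues are bounded, by Lemma 3 applied to the ground state of $H$. In case (ii), Lemma 4 bounds both partition functions at some inverse temperature below $\beta$.

By (3.2), replacing the $f_i$ by long Fourier truncations changes a pin by an arbitrarily small multiple of $\hat H_0+1$. The same holds in the free theory. By the min–max principle we may therefore assume that all the $f_i$ are trigonometric polynomials. We define $\hat H$ using the smaller of the two constants $c$.

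*The limit space.* Take limits along an arbitrary free ultrafilter. Call a sequence of vectors *admissible* if $\|\Psi\|_1$ is bounded and the spectral distributions of $\Phi_1$ and $\Phi_2$ are tight. The other fields of Lemma 2 are then tight by (2.7). With the inner product $\lim\langle\Psi',\Psi\rangle$, the admissible sequences span a closed subspace $\mathcal H$ of the Hilbert space ultraproduct.

Tightness is equivalent to equicontinuity of the characteristic functions at the origin. By Lemma 2 it is therefore preserved by $e^{iX}$ and $e^{it\hat H}$. These operators define strongly continuous unitary groups on $\mathcal H$. Let $H_*\ge0$ generate the time evolution. Bounded continuous functions of $\hat H$, or of a field, pass to the limit.

Keep the finitely many Fourier modes that occur in $V$ and $V'$, including the zero mode. Let $H_{\rm f}^J$ be their free Hamiltonian. On $\mathcal H$ these modes obey the Weyl relations and the free evolution exactly. The Stone–von Neumann theorem then gives
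$$\mathcal H=\mathcal F\otimes\mathcal H',\qquad H_*=H^J_{\rm f}\otimes1+1\otimes H'.\tag{3.7}$$
Both pins act on $\mathcal F$ alone. Lemma 3, applied to the ground state of $H$, supplies admissible sequences of limiting energy at most $C/R^2$ for any $R$. Hence $\inf\operatorname{spec}H'=0$. Nothing else is assumed about $H'$.

*Convergence of eigenvalues.* We claim that the $j$th eigenvalue of $K$ converges to the $j$th min–max value of $H_*+V$, and likewise for $K'$.

Eigenvectors with bounded eigenvalues are admissible by (3.3). The expectations of $\hat H$ and $V$ are lower semicontinuous, being suprema of expectations of bounded continuous functions. This gives the lower bound.

For the upper bound, take $\Psi$ in the form domain of $H_*+V$, represented by a bounded sequence. Let $0\le\theta\le1$ be continuous and compactly supported, with $\theta(0)=1$. Use the trial vectors
$$\Psi^{E,R}=\cos(\pi\nu/4)\,e^{-\Phi_1^2/R^2}e^{-\Phi_2^2/R^2}\,\theta(\hat H/E)\,\Psi.$$
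The first three factors are averages of unitaries. Those in the cosine have $q\to0$, and the Gaussians involve $e^{it\Phi_a}$ with $t$ of order $1/R$. Hence (2.6) gives
$$\lim\|\hat H^{1/2}\Psi^{E,R}\|\le\|H_*^{1/2}\Psi\|+C\|\Psi\|/R.$$

The cosine acts as the identity in the limit, since $\nu\le C\hat H/A$. It removes the field term, because by (2.8)
$$A\nu\cos^2(\pi\nu/4)\le CA\,\nu(2-\nu)\le o(1)\,(1+\hat H_0+\Phi_1^2+\Phi_2^2).$$

The commutators of $\Phi_1,\Phi_2,\nu$ tend to zero in norm, so the Gaussians make $\langle\Phi_a^2\rangle$ bounded and convergent. By (3.2), all fields in $V$ then have bounded second moments. Since $U$ grows linearly, $\langle V\rangle$ converges too.

Now let $E\to\infty$ and then $R\to\infty$. The limiting vectors tend to $\Psi$, and their energies are asymptotically at most $\langle\Psi,(H_*+V)\Psi\rangle$. The construction is linear, so it applies to any finite-dimensional trial space. This proves the claim.

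Part (i) follows from (3.7). In part (ii), the bound at a smaller inverse temperature makes the tails of the traces uniformly small. Therefore
$$Z_K(\beta)\to\operatorname{Tr}e^{-\beta(H^J_{\rm f}+V)}\,\operatorname{Tr}e^{-\beta H'},$$
and similarly for $K'$. The common factor is finite and nonzero, and it cancels in the ratio. The omitted free modes cancel in the same way. ∎

The Proposition holds along every sequence. Given a fixed bound on $Z_K(\beta_0)$, its errors are therefore below any prescribed tolerance once $S$ and $\ell$ exceed fixed thresholds.

## IV. FINITE-LATTICE CORRECTIONS

For even $\ell$, tile the lattice with cells of side $\ell$. These correspond to the unit cubes $\square$ of the continuum torus. Define
$$V_{\rm c}=\sum_\square\sum_{a=1,2}U(\phi_a(1_\square)),\qquad H_\ell=H+\frac{v_0}{\ell}\Big[\frac{A}{S\ell^d}\sum_x\nu_x+V_{\rm c}\Big].\tag{4.1}$$
Since $U$ is even, $H_\ell$ meets the conditions of Section II A. Let $\bar e_\ell$ be its bulk ground-state energy per site. On the lattice of side $b\ell$, put
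$$F_\ell(b)=\ln\operatorname{Tr}e^{-b\ell H_\ell/v_0}.$$

### A. Free magnons

On the continuum torus of side $b$, let $z(b)=\ln\operatorname{Tr}e^{-b(H_{\rm f}+V_{\rm c})}$. Let $\varepsilon(b)$ be the lowest eigenvalue of $H_{\rm f}+V_{\rm c}$.

First take $U(z)=z^2/2$. The pin then has rank one in each Bloch sector $k\in(-\pi,\pi]^d$. At frequency $\omega$ it multiplies the determinant of each component by $1+g$, where
$$g(k,\omega)=\sum_{n\in\mathbb Z^d}\frac{|\hat1_\square(k+2\pi n)|^2}{|k+2\pi n|^2+\omega^2}.$$

Compare this with a model in which the frequency $|k|$ is replaced by $\Omega(k)=(k^2+m(k))^{1/2}$. Here $m\ge0$ is smooth, even and supported in $|k|<\pi$, with $m(0)>0$. Define
$$\psi(k,\omega)=\ln\frac{(1+g)(k^2+\omega^2)}{\Omega^2+\omega^2}.$$
With $k_i,\omega\in(2\pi/b)\mathbb Z$ in the sums, the two models are related by
$$z-z_\Omega=-\sum_{k,\omega}\psi,\qquad\varepsilon-\varepsilon_\Omega=\sum_k\int\frac{d\omega}{2\pi}\,\psi.$$
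The singularity at the origin cancels in $\psi$. Thus $\psi$ is smooth and periodic in $k$, and all its derivatives are $O(\omega^{-2})$. By Poisson summation, these sums equal the corresponding integrals up to errors smaller than any power of $1/b$.

For the comparison model, $\varepsilon_\Omega=\sum_k(\Omega-|k|)$ and $z_\Omega=-b\varepsilon_\Omega+o(1)$. The Fourier transform of $\Omega$ decays rapidly. That of $|k|$, away from the origin, is
$$-\Gamma(\tfrac{d+1}2)\,\pi^{-(d+1)/2}\,|x|^{-d-1}.\tag{4.2}$$
Poisson summation therefore gives a constant $w$ such that both $-z(b)$ and $b\varepsilon(b)$ equal $wb^{d+1}+\alpha_d+o(1)$ as $b\to\infty$.

For each $b$, the quantities with finite $\kappa$ converge to these as $\kappa\to\infty$, by monotone convergence. Given $\delta>0$, we can thus choose an even $r\ge1/\delta$, and then $\kappa$, so that
$$|z(b)+wb^{d+1}+\alpha_d|\le\delta,\qquad|b\varepsilon(b)-wb^{d+1}-\alpha_d|\le\delta\tag{4.3}$$
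for all even $b\in[r,4r]$. From now on $r$ and $\kappa$ are fixed, and the constants in $O(\delta)$ depend only on $d$.

### B. Harmonic limit on a fixed lattice

Replace $V_{\rm c}$ in (4.1) by $V^0=\Phi_1^2+\Phi_2^2$. Call the resulting quantities $F^0_\ell(b)$ and $z^0(b)$. Keep $\ell$ and $b$ fixed, and let $S\to\infty$.

Use the occupation numbers $\nu_x$ as a basis. On vectors with finitely many bosons, $S^1_x/\sqrt S$ and $\sigma_xS^2_x/\sqrt S$ converge to canonical pairs. Moreover,
$$H+dNS(S+1)=\tfrac12\sum_{\langle xy\rangle}|\mathbf S_x+\mathbf S_y|^2,$$
so the scaled Hamiltonian, shifted by a constant, is a sum of nonnegative terms. On these vectors the transverse terms converge to the harmonic Hamiltonian. The longitudinal terms and the field term tend to zero.

The transverse terms and $V^0$ together dominate a positive multiple of
$$\frac1S\sum_x\big[(S^1_x)^2+(S^2_x)^2\big]\ge\frac1S\sum_x\nu_x(2S-\nu_x).$$
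Adding the field term gives a lower bound $c'\sum_x\nu_x^{1/4}$, with $c'>0$ independent of $S$. Vectors of bounded energy are therefore precompact, and every eigenvalue converges by the min–max principle. The same lower bound dominates the trace, so the partition function converges as well.

The harmonic frequencies are $\omega_k=S[\lambda(k)\lambda(k+Q)]^{1/2}$. The modes $k=0,Q$ form the two pinned zero modes, exactly as in the continuum. Near each of these two points $\omega_k$ is a cone of slope $v_0$, and elsewhere it is smooth. Poisson summation with (4.2) gives
$$-dNS(S+1)+\tfrac12\sum_k\omega_k=Ne_{\rm sw}-(\alpha_d+o(1))\frac{v_0}{L},$$
where $e_{\rm sw}$ is the bulk energy of linear spin-wave theory. This is the leading term computed in Ref. [4].

The thermal factors tend to their continuum values as $\ell\to\infty$, by dominated convergence. Hence, when $S\to\infty$ is followed by $\ell\to\infty$,
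$$F^0_\ell(b)+(b\ell)^{d+1}e_{\rm sw}/v_0\longrightarrow\alpha_d+z^0(b).\tag{4.4}$$
The corresponding $Z_K(b/2)$ stays bounded in the same limit.

### C. Induction on the length scale

Let $D_\ell=2^{d+1}F_\ell(r)-F_\ell(2r)$. We need the Proposition for only finitely many pins and values of $b$ and $\beta$. Take $S$ and $\ell$ large enough that its errors are at most $\delta$ in $\ln Z$, and at most $\delta/2r$ in the lowest eigenvalue.

Use it first to pass from $V^0$ to $V_{\rm c}$ in (4.4), for $b=r$ and $2r$. By (4.3), there is a power of two $\ell_1$, above the threshold, with the following property. For all sufficiently large $S$, $F_{\ell_1}(b)$ is within $3\delta$ of a constant times $b^{d+1}$, the constant being the same for both values of $b$. Thus
$$D_\ell\le2^{d+3}\delta\tag{4.5}$$
holds at $\ell=\ell_1$.

Suppose that (4.5) holds at some $\ell\ge\ell_1$. If $\delta$ is small enough, Lemma 1 applies to $H_\ell$ with $\tau=r\ell$.

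Take $b=r$ or $2r$, and consider the lattice of side $2b\ell$. Both $H_\ell$ and $H_{2\ell}$ define pinned Hamiltonians on it, in the units of scale $\ell$. Let $K$ be the first of these. Compare the boxes with $t_0=r\ell$ and $t_0=\infty$ in (2.2). Since $K\ge0$, this gives
$$\ln Z_K(r)\le O(\delta).$$
This is the hypothesis of part (ii) of the Proposition, with a bound independent of $\ell$ and $S$.

By scale invariance, the free partition function for the pin of $H_{2\ell}$ at $\beta=2b$ is $e^{z(b)}$. The Proposition and (4.3) therefore give
$$\big|F_{2\ell}(b)-F_\ell(2b)-(2^{d+1}-1)wb^{d+1}\big|\le3\delta,\qquad b=r,2r.\tag{4.6}$$
The terms in $w$ cancel in $D_{2\ell}$. By Lemma 1,
$$\begin{aligned}D_{2\ell}&\le\big[2^{d+1}F_\ell(2r)-F_\ell(4r)\big]+3(2^{d+1}+1)\delta\\&\le C_dD_\ell^2+3(2^{d+1}+1)\delta\le2^{d+3}\delta,\end{aligned}$$
provided $\delta$ is below a constant depending only on $d$. So (4.5) and (4.6) hold for every $\ell=2^j\ell_1$, with a single threshold on $S$.

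### D. Ground-state energy

By (2.2) and (4.5),
$$F_\ell(b)=-\bar e_\ell\,(b\ell)^{d+1}/v_0+O(\delta),\qquad b=r,2r.$$
Substituting in (4.6) gives
$$\bar e_\ell-\bar e_{2\ell}=(1-2^{-d-1})\frac{v_0w}{\ell^{d+1}}+O(\delta)\frac{v_0}{(r\ell)^{d+1}}.$$
At fixed $S$ we have $\|H_\ell-H\|/N\to0$ as $\ell\to\infty$, so $\bar e_\ell\to e_\infty$. Summing over all larger scales,
$$\bar e_\ell=e_\infty+\frac{v_0w}{\ell^{d+1}}+O(\delta)\frac{v_0}{(r\ell)^{d+1}}.\tag{4.7}$$

Now let $L=b\ell$, with $b\in[r,2r]$ even. Taking $t_0\to\infty$ in (2.2), the ground-state energy of $H_\ell$ on this lattice is
$$N\bar e_\ell+O(\delta)\,v_0/L.$$
By part (i) of the Proposition and (4.3), the same energy equals
$$E_0+\frac{v_0}{\ell}\Big(wb^d+\frac{\alpha_d}{b}\Big)+O(\delta)\frac{v_0}{L}.$$
Equate the two expressions and use (4.7). The terms in $w$ cancel, leaving
$$\frac{E_0}{N}-e_\infty=-(\alpha_d+O(\delta))\frac{v_0}{L^{d+1}}.\tag{4.8}$$

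Every even $L\ge r\ell_1$ lies between two such sizes, $b\ell$ and $(b+2)\ell$. Their ratio is at most $1+2\delta$. Since $E_0/N$ is monotone in $L$, (4.8) extends to all even $L\ge r\ell_1$. As $\delta$ is arbitrary, the Theorem is proved. ∎

## V. SUMMARY AND CONCLUSIONS

For the Heisenberg antiferromagnet in $d\ge2$ dimensions we have shown that
$$\lim_{S,L\to\infty}\frac{L^{d+1}}{S}\Big(e_\infty-\frac{E_0}{N}\Big)=2\sqrt d\,\alpha_d,$$
however the two limits are taken. On the square lattice $\alpha_2=1.437745$, so
$$\frac{E_0}{N}-e_\infty=-\frac{(4.06656+o(1))\,S}{L^3}.$$
This is the leading coefficient of Zheng and Hamer [4], now established with an error that is uniform in $L$.

At every sufficiently large fixed spin, the correction lies between two multiples of $L^{-3}$ for all large $L$. The exponent predicted in Refs. [1,2] is therefore exact there. Their amplitude is confirmed to leading order in $1/S$, since $v=v_0$ at that order.

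The argument does not extend to the chain, because the sum leading to (2.8) diverges logarithmically for $d=1$. This agrees with the observation in Ref. [4] that spin-wave theory gives the wrong conformal anomaly in one dimension.

Some questions remain open. The threshold $S_0$ comes from a compactness argument and is not explicit, so the Theorem makes no statement about $S=\frac12$. We have not proved the constant term $0.321151$ in (1.2), nor identified the amplitude at fixed $S$ with the renormalized velocity. The finite-lattice magnetization and energy gap, also calculated in Ref. [4], are not treated here.
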